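\documentclass[12pt]{amsproc}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\II}{\mathfrak{I}}
\newcommand{\Lt}{\otimes^{\mathbb L}}
\newcommand{\bb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\po}[1]{\langle #1\rangle}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}

\begin{document}

\title[Colored Khovanov homology of two-bridge knots]{Colored Khovanov Homology and the Refined $A$-Polynomial of Two-Bridge Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The homological volume conjecture predicts that the Poincar\'e polynomials of colored $\mathfrak{sl}(2)$ knot homology obey a $q$-difference equation, whose classical limit governs their growth for large color. We prove the first statement for every two-bridge knot, using Webster's reduced homology, and the second for positive real values of the parameters. Both follow from a closed formula for the homology in every color. In particular, the homology of a two-bridge knot $K$ colored by $S^n$ has dimension $\det(K)^n$.
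\end{abstract}

\maketitle

\section*{Foreword}

The lectures of Gukov and Saberi \cite{GS} lead up to a proposal of Fuji, Gukov and Su{\l}kowski \cite{FGS1}: the dependence of colored Khovanov homology on the color should be controlled by a $t$-deformation of the $A$-polynomial. The evidence for it consists of formulas for $(2,2m+1)$ torus knots and twist knots, obtained from physics and from conjectural differentials \cite{FGS1,FGS2,FGSS}. To turn it into a theorem, one has to compute an actual homology theory in infinitely many colors. We do this here for all two-bridge knots.

Most rigorous computations in arbitrary color concern other theories, namely HOMFLY homology or $\mathfrak{sl}(N)$ homology colored by exterior powers. They include torus knots \cite{HM,Wang,Xu}, and there is also much work on complexes of rational tangles \cite{Wed1,Hig}. For $\mathfrak{sl}(2)$, exterior powers give nothing beyond ordinary Khovanov homology. The colors that the conjecture requires are the symmetric powers, for which even the unreduced unknot has infinite-dimensional homology \cite{Web,Hog}. Finite-dimensional variants have been computed in small colors \cite{RvM}. We know of no earlier computation in all symmetric colors that covers two-bridge knots.

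Our method is to bound the homology from both sides and observe that the bounds meet. The upper bound comes from twisting rules, which are homological relatives of the skein rules in \cite{Wed1,SW}. The lower bound comes from splitting the color by a deformation, an idea that Wedrich used for HOMFLY homology \cite{Wed2}. Deformations of Webster's algebras appear in \cite{MW,KLSY}. The delicate step is closing the braid, where the obvious estimate is infinite.

We do not settle the conjecture for other knots, and we do not treat asymptotics at complex values of the parameters.

\section{What is the answer?}

Let $H_n(K)$ be Webster's reduced homology of a knot $K$, colored by the $(n+1)$-dimensional representation $S^n$ of $\mathfrak{sl}(2)$, over any field $\kk$. Its definition is recalled in Section~\ref{sec:cat}. Its Poincar\'e polynomial is $\PP_n(K;q,t)$, where $t$ records Webster's homological grading. Setting $t=-1$ gives the normalized colored Jones polynomial. (Our $n$ is one less than the color in \cite{GS}.) The symbol $\doteq$ means equality up to an overall factor $t^{\lambda_1n}q^{\lambda_2n^2+\lambda_3n}$, with constants $\lambda_i$ that depend only on the knot diagram. All framing and normalization conventions are absorbed in this factor.

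Every two-bridge knot, of either chirality, is obtained from a braid
\begin{equation}\label{braid}
\beta=\sigma_2^{a_m}\sigma_1^{-a_{m-1}}\cdots\sigma_1^{-a_2}\sigma_2^{a_1},\qquad m\text{ odd},\quad a_i\ge1,
\end{equation}
by joining positions $1$ and $2$ with a cup at the bottom and a cap at the top, and closing position $3$. Its determinant $p$ is the numerator of the continued fraction $[a_1,\dots,a_m]$; see \cite[Ch.~12]{BZ}.

Write $(z;q)_k=\prod_{i=0}^{k-1}(1-zq^i)$, and let $\binom{a}{b}_q$ be the Gaussian binomial, which is zero unless $0\le b\le a$. For $0\le r,k\le n$ define two matrices, a row vector and a column vector:
\begin{align*}
U_{rk}&=\binom{n-k}{n-r}_{\!q}\,t^kq^{k(n-r)+k(k+1)/2}, &
V_{rk}&=\binom{k}{r}_{\!q}\,t^kq^{k(k+1)/2},\\
c_k&=t^{2k}q^{k(n+1)}\,\frac{(-tq;q)_k\,(-tq;q)_{n-k}}{(-tq;q)_n}, &
\delta_k&=\delta_{k,0}.
\end{align*}

\begin{theorem}\label{thm:formula}
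Let $K$ be the two-bridge knot given by \eqref{braid}. Delete the leftmost letter of $\beta$, replace each remaining $\sigma_2$ by $U$ and each $\sigma_1^{-1}$ by $V$, and call the product $M_\beta$. Then for all $n$,
\begin{equation}\label{main}
\PP_n(K;q,t)\doteq c\,M_\beta\,\delta .
\end{equation}
In particular, $\dim H_n(K)=p^n$ and $\PP_n(K;1,t)\doteq\PP_1(K;1,t)^n$.
\end{theorem}

\begin{example}
For the trefoil, $\beta=\sigma_2^3$. The $q$-binomial theorem gives $(U^2\delta)_r=\binom nr_q(-tq;q)_n/(-tq;q)_{n-r}$, so
\begin{equation}\label{trefoil}
\PP_n(3_1)\doteq\sum_{r=0}^n\binom nr_{\!q}\,t^{2r}q^{r(n+1)}(-tq;q)_r .
\end{equation}
This is the expression predicted in \cite{FGS1,FGS2}. For the figure-eight knot, $\beta=\sigma_2\sigma_1^{-1}\sigma_2^2$, and multiplying out the $3\times3$ matrices gives
\begin{align*}
\PP_2(4_1)\doteq{}&1+(q+q^2)t+(2q^3+q^4)t^2+2(q^4+q^5)t^3+(q^5+3q^6+q^7)t^4\\
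&+2(q^7+q^8)t^5+(q^8+2q^9)t^6+(q^{10}+q^{11})t^7+q^{12}t^8 .
\end{align*}
This too agrees with the prediction of \cite{FGS2} at $a=q^2$.
\end{example}

The two halves of the conjecture are consequences of \eqref{main}.

\begin{theorem}\label{thm:curve}
Let $K$ be a two-bridge knot.
\begin{enumerate}
\item[(a)] There are polynomials $\alpha_0,\dots,\alpha_d\in\mathbb Z[x,q,t]$, without a common factor, such that
\[
\sum_{i=0}^d\alpha_i(q^n;q,t)\,\PP_{n+i}(K;q,t)=0\qquad\text{for all large }n.
\]
At $t=-1$ this is a nonzero left multiple of the minimal recursion of the colored Jones polynomial.
\item[(b)] Fix $t>0$ and $x>0$ with $x\ne1$, and put $\hbar=(\log x)/n$. Then
\[
S_0(x,t)=\lim_{n\to\infty}\hbar\log\PP_n(K;e^\hbar,t)
\]
exists. For all but countably many $x$ it is differentiable in $x$, and $y=\exp(x\,\partial_xS_0)$ lies on the curve
\[
A^{\mathrm{ref}}(x,y;t):=\sum_i\alpha_i(x;1,t)\,y^i=0 .
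\]
\end{enumerate}
\end{theorem}

\section{Categorification}\label{sec:cat}

We need Webster's algebras for $\mathfrak{sl}(2)$, together with a deformation. Diagrams have up to three red strands and some black strands. The $i$-th red strand carries a monic polynomial $f_i(z)$ of degree $n$, with coefficients in a base ring $R$. The \textsl{undeformed} case is $R=\kk$ and $f_i=z^n$.

Region $i$ lies immediately to the right of the $i$-th red strand, and region $0$ lies to the left of all of them. An idempotent $e_\kappa$ specifies the number $k_i$ of black strands in each region. Let $\tilde T$ be the algebra of operators on $\bigoplus_\kappa R[x_1,x_2,\dots]e_\kappa$, with one variable for each black strand, generated by:
\begin{itemize}
\item the $e_\kappa$ and the \textsl{dots} $x_j$;
\item the divided differences $\psi_j$, for neighboring black strands in one region;
\item the moves of a black strand across the $i$-th red strand, which multiply by $f_i(x_j)$ going left and by $1$ going right.
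\end{itemize}
Dots, divided differences and moves have degrees $2$, $-2$ and $n$. We record degree by a variable $v$, and set $q=v^2$. The algebra $T$ is the quotient of $\tilde T$ by the \textsl{violating} idempotents, those with $k_0>0$. From now on $\kappa=(k_1,k_2,k_3)$, or a shorter list if there are fewer red strands.

Let $\tilde B_i$ be the bimodule of operators between the polynomial representations before and after exchanging $f_i$ and $f_{i+1}$, generated by the identity maps of the summands with $k_i=0$. These maps are the red crossings, and we give them degree $0$. Killing violating idempotents on both sides gives $B_i$.

In the undeformed case these are Webster's algebras and braiding bimodules, by his basis theorems \cite[\S\S4, 6]{Web}. In general, his local relations hold with $f_i(x)$ in place of $x^n$, so reduced diagrams times monomials in the dots still span $\tilde T$ and $\tilde B_i$. They remain independent under every specialization of $R$, because each acts as a nonzero multiple of its permutation plus shorter permutations. Hence all these objects commute with base change. The coefficients of
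\[
\chi(z)=\prod_j(z-x_j)
\]
commute with every diagram. Reflecting diagrams from top to bottom exchanges left and right modules, and we denote this by $M\mapsto\dot M$.

Put $P_\kappa=e_\kappa T$. The \textsl{standard module} $\Delta_\kappa$ is its quotient by the diagrams that factor through a lexicographically larger $\kappa'$. The exact functors $\FF$ and $\II$ add a black or a red strand on the right, so that $P_\kappa=\FF^{k_3}\II\FF^{k_2}\II P_{(k_1)}$. For projective $M$, let $\Delta(M,k)$ be the quotient of $\FF^k\II M$ by the diagrams that factor through an idempotent with fewer than $k$ strands in the last region. Thus
\[
\Delta_{(j,k)}=\Delta(P_{(j)},k),\qquad\Delta_{(j,k,0)}=\II\Delta_{(j,k)},\qquad\Delta_{(j,0,k)}=\Delta(P_{(j,0)},k).
\]
We use the following results of Webster, all in the undeformed case \cite[\S\S4--6]{Web}.

\begin{enumerate}
\item[(W1)] The ungraded Grothendieck group, complexified, is $(S^n)^{\otimes3}$. If $w$ is the highest weight vector, then
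\[
[P_\kappa]=F^{k_3}\bigl(F^{k_2}(F^{k_1}w\otimes w)\otimes w\bigr),\qquad[\Delta_\kappa]=F^{k_1}w\otimes F^{k_2}w\otimes F^{k_3}w.
\]
Tensoring with $B_i$ exchanges two factors, and $\dim Me_\kappa$ is the Shapovalov pairing of $[M]$ with $[P_\kappa]$.
\item[(W2)] The algebra $T$ is standardly stratified. It has a bimodule filtration with quotients $\dot\Delta_\kappa\otimes_{E_\kappa}\Delta_\kappa$. Here $E_\kappa$ is the tensor product of the cyclotomic nilHecke algebras of the regions, and $\Delta_\kappa$ is projective over it.
\item[(W3)] The coproduct of $F$ lifts to exact sequences
\[
0\to v^{n-2k}\Delta(\FF M,k)\to\FF\Delta(M,k)\to\Delta(M,k+1)\to0 .
\]
\item[(W4)] Derived tensor product with $B_i$ commutes with $\FF$, and for $B_1$ also with adding the third red strand. Moreover,
\[
\Delta_{(k,0)}\Lt B_1\cong v^{kn}\Delta_{(0,k)},\qquad\Delta_{(j,k,0)}\Lt B_2\cong v^{kn}\Delta_{(j,0,k)}.
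\]
\end{enumerate}

Now cut $K$ open to a long knot. Webster assigns to it an endofunctor of the category for $S^n$, which is an isotopy invariant \cite[\S\S7--8]{Web}. The highest weight subcategory is that of graded vector spaces, and $H_n(K)$ is the homology of the value of this functor on $\kk$.

Concretely, take three red and $n$ black strands. The cup produces the simple left module $L$, for which $e_{(n,0,0)}L$ is the coinvariant algebra $\kk[x_1,\dots,x_n]/(\chi-z^n)$, graded symmetrically, and all other idempotents act by zero. Here and below, a polynomial in $z$ used as a relation stands for its coefficients. The generator $\sigma_i$ acts by $B_i\Lt_T-$, its inverse acts by $\RHom_T(B_i,-)$, and the cap is $\dot L\Lt_T-$. Up to overall shifts of the kind allowed by $\doteq$,
\begin{equation}\label{def}
H_n(K)=H_*\bigl(\dot L\Lt_T\beta L\bigr).
\end{equation}

\section{Twisting}

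For a complex $C$, let $\po C$ be the Poincar\'e polynomial of its homology, with $t$ counting Tor degree. We write $[k]!$ and $\bb hm$ for the factorials and binomials that are symmetric in $v\leftrightarrow v^{-1}$. Thus $\binom hm_q=v^{m(h-m)}\bb hm$.

Write $g\preceq g'$ if $g'-g$ is a quotient of Laurent polynomials with nonnegative coefficients. Then $g\le g'$ at $v=t=1$, \emph{with equality only if $g=g'$}. The Poincar\'e polynomial of an iterated cone is $\preceq$ the sum of those of its terms. In this section everything is undeformed.

\begin{lemma}\label{lem:cones}
Let $M$ be projective, and let $m$ run from $0$ to $h$.
\begin{enumerate}
\item[(a)] $\Delta(M,h)$ is an iterated cone of the projectives $\FF^{h-m}\II\FF^mM$, with multiplicities $t^mv^{m(n-h+1)}\bb hm$.
\item[(b)] $\FF^h\II M$ has a filtration by the modules $\Delta(\FF^mM,h-m)$, with multiplicities $v^{m(n-h+m)}\bb hm$.
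\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use (W3) to write $\Delta(M,k+1)$ as a cone, for $k=h-1,\dots,0$ in turn. The terms are indexed by $m$-element subsets of $\{0,\dots,h-1\}$, and each element $k$ contributes $tv^{n-2k}$. For (b), apply (W3) repeatedly, starting from $\II M=\Delta(M,0)$. The terms are indexed by sequences $0\le k_1\le\dots\le k_m\le h-m$, and each entry contributes $v^{n-2k_i}$. Summing gives the stated binomials.
\end{proof}

Call a complex $N$ of left modules \textsl{primitive} if its homology is finite-dimensional and killed by every $e_\kappa$ with $k_3>0$. Abbreviate $e_k=e_{(n-k,k,0)}$, and define a vector $\mu(N)$ by
\[
\po{e_kN}=v^{k^2}\,[k]!\,[n-k]!\;\mu_k(N).
\]
The module $L$ is primitive, and $\mu(L)=\delta$.

\begin{lemma}\label{lem:twist}
If $N$ is primitive, so are $\sigma_2N$ and $\sigma_1^{-1}N$. Furthermore,
\begin{gather}
\po{\Delta_{(n-k,k,0)}\Lt\sigma_2N}=t^kv^{k(2n-k+1)}\po{e_kN},\label{std}\\
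\mu(\sigma_2N)\preceq U\mu(N),\qquad\mu(\sigma_1^{-1}N)\preceq t^{-n}q^{-n(n+1)/2}\,V\mu(N).\label{rules}
\end{gather}
\end{lemma}

\begin{proof}
If $k_3>0$, then $e_\kappa B_i$ lies in the image of $\FF$ by (W4). It therefore has a resolution by projectives with a black strand in region $3$, and so does its reflection $B_ie_\kappa$. Hence $e_\kappa$ kills the homology of $\sigma_i^{\pm1}N$. Finite-dimensionality will follow from \eqref{rules}.

By (W4), the left side of \eqref{std} is $v^{kn}\po{\Delta(P_{(n-k,0)},k)\Lt N}$. The terms in Lemma~\ref{lem:cones}(a) are $P_{(n-k,m,k-m)}$. Only $m=k$ pairs nontrivially with $N$, and it occurs once, with shift $t^kv^{k(n-k+1)}$. This proves \eqref{std}.

By Lemma~\ref{lem:cones}(b), $P_{(n-r,r,0)}$ is filtered by the $\Delta_{(n-k,k,0)}$ with multiplicities $v^{(r-k)(n-k)}\bb rk$. Hence
\[
\po{e_r\sigma_2N}\preceq\sum_{k\le r}\bb rk\,t^kv^{(r-k)(n-k)+k(2n-k+1)}\po{e_kN}.
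\]
In terms of $\mu$, the coefficient becomes $\binom{n-k}{n-r}_qt^kv^{2k(n-r)+k(k+1)}=U_{rk}$.

Finally, $e_r\sigma_1^{-1}N=\RHom(B_1e_r,N)$. By (W4), $B_1e_r$ is the reflection of $v^{(n-r)n}\II\FF^r\Delta(P_{(0)},n-r)$. Lemma~\ref{lem:cones}(a), with $m=n-k$, gives
\[
\po{e_r\sigma_1^{-1}N}\preceq\sum_{k\ge r}\bb{n-r}{n-k}\,t^{k-n}v^{-(n-r)n-(n-k)(r+1)}\po{e_kN}.
\]
In terms of $\mu$, the coefficient becomes $\binom kr_qt^{k-n}v^{k(k+1)-n(n+1)}$, as claimed.
\end{proof}

\section{Deformation}

We now let the polynomials $f_i$ vary. Extending scalars, we may assume that $\kk$ is algebraically closed. Call $f_i$ \textsl{generic} if its coefficients are independent variables, the coefficient of $z^{n-j}$ having degree $2j$.

\begin{lemma}\label{lem:flat}
Let the $f_i$ be generic and independent, and let $R$ be the polynomial ring in their coefficients. Then $T$, $B_i$ and $\Delta_\kappa$ are free $R$-modules of finite rank.
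\end{lemma}

\begin{proof}
These graded modules are finitely generated, by Nakayama's lemma. It suffices to show that their fibers at points where $f_1f_2f_3$ has distinct roots are at least as large as their undeformed fibers.

At such a point, let $I$ be a set of roots, one for each black strand. An assignment of the elements of $I$ to the black strands of $e_\kappa$ is \textsl{admissible} if every root of $f_i$ lies to the right of the $i$-th red strand. The generators of $\tilde T$ act on functions on all assignments, by the same formulas as on polynomials. They preserve the space $W_I$ of functions supported on admissible ones, because a move to the left multiplies by zero exactly when it destroys admissibility. Violating idempotents kill $W_I$.

The dots separate the assignments for a given $\kappa$, and the other generators connect any two admissible configurations. So the $W_I$ are simple $T$-modules, and $\chi$ distinguishes them. It follows that:
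\begin{itemize}
\item $T$ surjects onto $\bigoplus_I\operatorname{End}W_I$;
\item $B_i$ surjects onto $\bigoplus_I\Hom(W_I,W'_I)$, where $W'_I$ is formed after exchanging $f_i$ and $f_{i+1}$;
\item $\Delta_\kappa$ surjects onto $\bigoplus_I\Hom(W_I,e_\kappa W_I)$, summed over those $I$ that contain exactly $k_i$ roots of each $f_i$. Indeed, larger idempotents kill these $W_I$.
\end{itemize}

Embed $(S^n)^{\otimes3}$ in $(\mathbb C^2)^{\otimes3n}$, with one tensor factor for each root. The Shapovalov form is the restriction of the form in which the standard basis $w_I$ is orthonormal, and $\dim e_\kappa W_I$ is the coefficient of $w_I$ in $[P_\kappa]$. So the three targets have exactly the undeformed dimensions given by (W1).
\end{proof}

The same proof works with two red strands, and freeness persists under specialization of the $f_i$. The undeformed $B_1$ has a finite projective resolution as a left module, by (W4) and Lemma~\ref{lem:cones}(a), and this resolution lifts to the deformation. Consequently $\sigma_2$ and $\sigma_1^{-1}$ commute with derived base change.

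The cup deforms whenever $f_1=f_2=f$. Place $R[x_1,\dots,x_n]/(\chi-f)$ at the idempotent $(n,0,0)$ and zero elsewhere. This is a $T$-module, because the double crossings of a black strand with the adjacent red strands equal $f(x_j)=0$. It is free over $R$, and we still call it $L$.

\begin{lemma}\label{lem:lower}
$\dim H_n(K)\ge p^n$.
\end{lemma}

\begin{proof}
Take $f_1=f_2=f_3=f$ generic. The complex \eqref{def} deforms to a complex of graded free $R$-modules, whose minimal model has rank $\dim H_n(K)$. So it suffices to find a fiber whose homology has dimension at least $p^n$. Specialize $f$ to a polynomial with distinct roots $\xi_1,\dots,\xi_n$.

The module $L$ lies in the block of $T$ on which $\chi-f$ is nilpotent, and the $B_i$ preserve this block. To describe it, complete $\tilde T$, $\tilde B_i$ and the polynomial representation at the central ideal $(\chi-f)$. Completion is exact, so the representation remains faithful. The dots now have generalized eigenvalues $\xi_1,\dots,\xi_n$, each occurring once, so $x_j-x_{j+1}$ is invertible. We may thus replace the generator $\psi_j$ by the transposition $1-(x_j-x_{j+1})\psi_j$.

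The transpositions identify all summands that differ by reordering strands within a region. Up to Morita equivalence, we may therefore label the black strands by their eigenvalues and record only the region of each one. The polynomial representation becomes
\[
\bigotimes_{j=1}^n\kk[[x_j-\xi_j]]^{\oplus4},
\]
with the tensor product completed. Each remaining generator acts in one factor. It is a dot, or it moves the $j$-th strand and multiplies by $1$ or $f(x_j)$.

Since $f(x_j)$ is a unit times $x_j-\xi_j$, the operators in the $j$-th factor form the completed algebra for the color $S^1$ with one black strand. The bimodule $\tilde B_i$ is generated by the summands with no strand in region $i$, so it is likewise a tensor product. Now kill the violating idempotents. The block of $T$, the bimodules $B_i$ and the module $L$ become the $n$-th tensor powers of their undeformed counterparts for $S^1$.

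By the K\"unneth formula, the fiber has homology $H_1(K)^{\otimes n}$. The Euler characteristic of $H_1(K)$ is the Jones polynomial, whose absolute value at $q=-1$ is $p$. Hence $\dim H_1(K)\ge p$.
\end{proof}

\section{Closing the braid}

It remains to apply the cap. Consider two red strands and $\kappa=(n-k,k)$. The nilHecke algebras of the two regions act on $\Delta_\kappa$. They do so through their cyclotomic quotients, even after deformation, because the cyclotomic relations are double crossings through violating or larger idempotents.

A nilHecke algebra is a matrix algebra over symmetric polynomials. Its cyclotomic relation says that the characteristic polynomial of the dots divides $f_i$. So $E_\kappa$ is a matrix algebra, of graded size $[k]!\,[n-k]!$, over
\[
\mathsf E=R[a,\bar a,b,\bar b]/(a\bar a-f_1,\ b\bar b-f_2).
\]
Here $a,\bar b$ are monic polynomials of degree $n-k$, and $b,\bar a$ are monic of degree $k$. The polynomials $a$ and $b$ are the characteristic polynomials of the dots in regions $1$ and $2$, so $\chi=ab$. We regard $E_\kappa$-modules as $\mathsf E$-modules, which divides their graded dimensions by $[k]!\,[n-k]!$. In the undeformed case, put
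\[
G_k=\mathsf E/(a-\bar b,\ \bar a-b)=\kk[a,b]/(ab-z^n).
\]
This is the cohomology ring of a Grassmannian, and $\po{G_k}=\binom nk_q$.

\begin{lemma}\label{lem:cap}
Over the undeformed algebra with two red strands, the complex $Y_k=\dot L\Lt\dot\Delta_{(n-k,k)}$ is isomorphic to the $\mathsf E$-module $G_k$ shifted by $t^kv^k$.
\end{lemma}

\begin{proof}
In Lemma~\ref{lem:cones}(a), only the term $m=k$ pairs nontrivially with $\dot L$. So $Y_k$ lies in one homological degree, and as an $\mathsf E$-module
\[
\po{Y_k}=t^kv^{k(n-k+1)}\bb nk=t^kv^k\binom nk_{\!q}.
\]
Now take $f_1=f_2=f$ generic. By Lemma~\ref{lem:flat} and Nakayama's lemma, the deformed $Y_k$ is a free $R$-module of rank $\binom nk$ in that degree. On it, $ab=\chi$ acts as $f$, because $\chi$ does so on $L$. Cancelling monic factors in $ab=a\bar a=b\bar b$ gives $\bar a=b$ and $\bar b=a$.

Thus the deformed $Y_k$ is a module over the polynomial ring $\kk[a,b]$, which is itself free of rank $\binom nk$ over $R$. Being free over $R$, the module is maximal Cohen--Macaulay, so it is free over $\kk[a,b]$. Its rank is one. Setting $f=z^n$ finishes the proof.
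\end{proof}

Write $\beta L=\sigma_2N$, and define the complex of $\mathsf E$-modules
\[
D_k=\Delta_{(n-k,k,0)}\Lt\beta L .
\]
The cap module for three red strands is $\II\dot L$. Therefore (W2) and Lemma~\ref{lem:cap} exhibit \eqref{def} as an iterated cone of the complexes $t^kv^k\,G_k\Lt_{\mathsf E}D_k$, for $0\le k\le n$. By \eqref{std},
\begin{equation}\label{Dk}
\po{D_k}=t^kv^{k(2n+1)}\mu_k(N).
\end{equation}

For $0<k<n$ the module $G_k$ has infinite projective dimension over $\mathsf E$, so the size of $D_k$ alone gives no finite bound. The next lemma overcomes this by using the fact that $K$ has one component.

\begin{lemma}\label{lem:koszul}
$\displaystyle\po{G_k\Lt_{\mathsf E}D_k}\preceq\frac{(-tq;q)_k\,(-tq;q)_{n-k}}{(-tq;q)_n}\,\po{D_k}$.
\end{lemma}

\begin{proof}
Deform only the red strand that enters the braid at position $3$, giving it a generic polynomial. The strands of the cup keep $z^n$. Since $K$ is a knot, the deformed strand leaves the braid at position $1$ or $2$. Suppose it leaves at position $1$. The other case is obtained by exchanging $(a,\bar a,n-k)$ with $(b,\bar b,k)$ in what follows, and the claimed bound is symmetric under this exchange.

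We obtain a complex $D'$ over
\[
\mathsf E'=\kk[a,\bar a]\otimes\kk[b,\bar b]/(b\bar b-z^n),
\]
with $D_k=\mathsf E\Lt_{\mathsf E'}D'$ by Lemma~\ref{lem:flat}. Both $\mathsf E$ and $G_k$ are quotients of $\mathsf E'$ by regular sequences. Writing $\Kos$ for the Koszul complex on the coefficients of a polynomial, we have
\begin{equation}\label{kos}
D_k\simeq\Kos(D';\,a\bar a-z^n),\qquad G_k\Lt_{\mathsf E}D_k\simeq\Kos(C;\,a-\bar b),
\end{equation}
where $C=\Kos(D';\,\bar a-b)$.

The coefficients $\zeta_1,\dots,\zeta_n$ of $\chi-z^n$ kill $L$. So $L$ is a dg module over $T\otimes\Lambda(\eta_1,\dots,\eta_n)$, where $d\eta_i=\zeta_i$. This dg algebra is free over $T$, so projective and injective resolutions over it also compute derived functors over $T$. The $\zeta_i$ act in the same way on both sides of every bimodule in use. Hence the action of the $\eta_i$ is carried through the braid, and we may take $D'$ to be a dg module over $\mathsf E'\otimes\Lambda(\eta_1,\dots,\eta_n)$.

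Subtracting $\eta_i$ from the $i$-th Koszul generator in \eqref{kos}, and using $\chi=ab$, gives
\[
D_k\simeq\Kos\bigl(D';\,a(\bar a-b)\bigr).
\]
Let $u_1,\dots,u_k$ be the coefficients of $\bar a-b$. As $a$ is monic, the $n$ coefficients of $a(\bar a-b)$ are obtained from $(u_1,\dots,u_k,0,\dots,0)$ by a unitriangular matrix. So $D_k$ is quasi-isomorphic to $C$ tensored with an exterior algebra on generators of degrees $tq^{k+1},\dots,tq^n$. That is,
\[
\po{D_k}=\po C\,\frac{(-tq;q)_n}{(-tq;q)_k}.
\]
On the other hand, the coefficients of $a-\bar b$ have degrees $q,\dots,q^{n-k}$. So \eqref{kos} gives $\po{G_k\Lt_{\mathsf E}D_k}\preceq\po C\,(-tq;q)_{n-k}$. Eliminating $\po C$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
By \eqref{Dk} and Lemma~\ref{lem:koszul}, the Poincar\'e polynomial of \eqref{def} is $\preceq c\,\mu(N)$. By Lemma~\ref{lem:twist}, this is $\preceq cM_\beta\delta$ times a power of $t^{-n}q^{-n(n+1)/2}$.

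Set $q=1$, and consider vectors with entries $\binom nk g^{n-k}h^k$. The vector $\delta$ corresponds to $(g,h)=(1,0)$, and the binomial theorem gives
\[
U:(g,h)\mapsto(g,\,g+th),\qquad V:(g,h)\mapsto(g+th,\,th).
\]
The row vector $c$ takes the value $(g+t^2h)^n$. So $cM_\beta\delta$ at $q=1$ is the $n$-th power of its value for $n=1$. At $t=1$ these maps are the usual recursion for the numerators of $[a_1,\dots,a_m]$, with $c$ supplying the last step. The upper bound therefore has total dimension $p^n$. By Lemma~\ref{lem:lower} it is attained at $v=t=1$, and hence identically.
\end{proof}

\section{Epilogue: the refined curve}

Expanding \eqref{main} gives
\[
\PP_n=\sum_{\mathbf k}\omega(n,\mathbf k),\qquad\mathbf k=(k_1,\dots,k_\ell),
\]
with one index for each matrix in $M_\beta$, read from right to left. The sum runs over the integer points of $n\Pi$, for the following polytope $\Pi$. With $s_0=0$, a factor $U$ imposes $s_{i-1}\le s_i\le1$, and a factor $V$ imposes $0\le s_i\le s_{i-1}$. The first factor is always $U$. We include the overall normalization in $\omega$.

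\begin{proof}[Proof of Theorem \ref{thm:curve}]
(a) The summand is a product of Gaussian binomials, factors $(-tq;q)_j^{\pm1}$, and powers of $t$ and $q$. All arguments are linear in $(n,\mathbf k)$, except that the exponent of $q$ is quadratic. Each such factor is $q$-holonomic over $\mathbb Q(t)$, and $q$-holonomic functions are closed under products, linear substitutions and finite sums \cite{GL}. So $\PP_n$ satisfies a nonzero recursion with polynomial coefficients.

Dividing by their common factor preserves the recursion for large $n$. After this division, neither $q=1$ nor $t=-1$ makes all the coefficients vanish. At $t=-1$ we thus have a nonzero recursion for the colored Jones polynomial. The left ideal of such recursions over $\mathbb Q(x,q)$ is generated by the minimal one.

(b) Put $u=\log x$. For $q,t>0$ every summand is positive. Comparing sums of logarithms with integrals gives
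\[
\log\omega(n,\mathbf k)=n\,\Phi(\mathbf k/n,u)+O(\log n),
\]
uniformly in $\mathbf k$ and locally uniformly in $u\ne0$. A binomial $\binom{nr}{ns}_q$ contributes $\gamma(r)-\gamma(s)-\gamma(r-s)$ to $\Phi$, where
\[
\gamma(s)=\int_0^s\log|1-e^{u\tau}|\,d\tau .
\]
Every other factor contributes a function that is smooth on all of $\Pi$. There are polynomially many terms, so
\[
\tfrac1n\log\PP_n\longrightarrow\varphi(u):=\max_\Pi\Phi(\,\cdot\,,u),\qquad S_0=u\,\varphi(u).
\]
Since $\PP_n$ has nonnegative coefficients, $\varphi$ is convex on each half-line. It is therefore differentiable outside a countable set.

We claim that every maximizer is an interior point of $\Pi$. As $\gamma(s)-s\log s$ is smooth, each binomial contributes a smooth function plus the concave function $r\log r-s\log s-(r-s)\log(r-s)$. At a boundary point, take the first binomial with $s=0$ or $s=r$. It has $r>0$, because all earlier inequalities are strict. Along a segment into the interior, its contribution has derivative $+\infty$, while concavity keeps the other derivatives bounded below. This proves the claim.

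Now fix $q$ and increase $n$. For $\mathbf s=\mathbf k/n$ in a compact subset of the interior, $\omega(n+i,\mathbf k)/\omega(n,\mathbf k)$ converges uniformly to $Y(\mathbf s)^i$. Differentiating $n\Phi(\mathbf k/n,n\hbar)$ in $n$ gives
\[
\log Y=\Phi-\mathbf s\cdot\nabla_{\mathbf s}\Phi+u\,\partial_u\Phi .
\]
Suppose $\varphi$ is differentiable at $u$. At any maximizer $\nabla_{\mathbf s}\Phi=0$. Also $\partial_u\Phi=\varphi'(u)$ there, since $\Phi(\mathbf s,\cdot)\le\varphi$ with equality at $u$. So $Y$ has the same value
\[
\exp(\varphi+u\varphi')=\exp(x\,\partial_xS_0)=y
\]
at all maximizers. Any neighborhood of the maximizers carries all but an exponentially small fraction of both $\PP_n$ and $\PP_{n+i}$. Hence $\PP_{n+i}/\PP_n\to y^i$. Dividing the recursion by $\PP_n$ and letting $n\to\infty$ gives $A^{\mathrm{ref}}(x,y;t)=0$.
\end{proof}

\begin{example}
For the trefoil we can work with the single sum \eqref{trefoil}. With $z=q^r$, the equation for the maximizer and the ratio in $n$ are
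\[
t^2x(z-x)(1+tz)=z(1-z),\qquad y=\frac{(1-x)z^2}{z-x}.
\]
Eliminating $z$ gives
\[
(1+t^3x)\,y^2-\bigl(1-t^2x+2t^2(1+t)x^2+t^5x^3+t^6x^4\bigr)\,y+t^4x^3(x-1)=0,
\]
which is the refined curve displayed in \cite{GS}.
\end{example}

The link to the classical $A$-polynomial passes through $t=-1$. L\^e \cite{Le} proved that the minimal colored Jones recursion of a two-bridge knot reduces at $q=1$ to the $A$-polynomial, up to a factor depending only on $x$, whenever the non-abelian factor of the $A$-polynomial is irreducible over $\mathbb Z$ and has degree $(p-1)/2$ in $y$. This includes all twist knots. For these knots, Theorem~\ref{thm:curve} shows that the recursion of colored Khovanov homology, specialized to $t=-1$, contains a quantization of the $A$-polynomial as a right factor. We have not determined the minimal order of the refined recursion, so we do not know whether the complementary factor is always trivial.

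\end{document}
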